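\documentclass[a4paper,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\usepackage[margin=3cm]{geometry}
\setlist[enumerate]{label=(\roman*)}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\card}{card}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Lie}{Lie}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\PP}{\mathbb P}
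\newcommand{\E}{\mathbb E}
\newcommand{\1}{\mathbf 1}
\newcommand{\g}{\mathfrak g}
\newcommand{\kn}{\mathfrak n}
\newcommand{\kl}{\mathfrak l}
\newcommand{\kb}{\mathfrak b}
\newcommand{\kt}{\mathfrak t}
\newcommand{\km}{\mathfrak m}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cR}{\mathcal R}
\newcommand{\eps}{\varepsilon}

\title{Convergence in law of random walks on finite-volume spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Consider a random walk on the quotient of a real Lie group by a lattice. Suppose that the driving measure $\mu$ has a finite first moment, and that the algebraic group it spans in the adjoint representation has a semisimple non-compact part. We prove that, from every starting point $x$, the distribution $\mu^{*n}*\delta_x$ is asymptotic to an almost periodic sequence of measures, and converges if $\mu$ is aperiodic. This removes the Cesàro averages from the equidistribution theorems of Benoist-Quint and Bénard-de Saxcé, and answers a question of Benoist and Quint. We also extend the equidistribution of trajectories to groups with compact factors.
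\end{abstract}

\tableofcontents

\section{Introduction}

Let $G$ be a real Lie group, $\Lambda$ a lattice in $G$ and $\mu$ a probability measure on $G$. Independent instructions $g_1,g_2,\dots$ of law $\mu$ move a point $x$ of $\Omega=G/\Lambda$ along the trajectory $x_n=g_n\cdots g_1x$. This paper determines the asymptotic behaviour of the law $\mu^{*n}*\delta_x$ of $x_n$.

When $\mu$ is compactly supported and spans a semisimple group without compact factors, Benoist and Quint \cite{BQ1,BQ2,BQ3} proved that the averages $\frac1n\sum_{k<n}\mu^{*k}*\delta_x$ tend to a homogeneous measure. Bénard and de Saxcé \cite{BS}, using the measure classification of Eskin and Lindenstrauss \cite{EL}, obtained the same conclusion under a first moment condition. Averaging is what makes the limit measures stationary, and Benoist and Quint asked whether one can do without it \cite[Question~3]{BQintro}.

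Positive answers are known in three situations. Walks on tori and on some nilmanifolds have been treated by Fourier analysis, starting with Bourgain, Furman, Lindenstrauss and Mozes \cite{BFLM,HS,HLL}. Bénard \cite{Ben} settled the case where two convolution powers of $\mu$ are not mutually singular, which excludes for instance the generators of a free semigroup. Bénard and He \cite{BH1,BH2} settled the case where $G$ is simple and $\mu$ is Zariski dense in $G$ with a finite exponential moment; see also \cite{BZ} for non-linear perturbations. The general question is recorded as open in \cite{BH2}. We answer it here. We also allow compact factors, which is the first problem in the concluding section of \cite{BS}.

\subsection{Main results}

Write $S$ for the support of $\mu$ and $\Gamma$ for the closed subgroup generated by $S$. Let $H$ be the Zariski closure of $\Ad\Gamma$, and $H^{nc}$ the smallest normal algebraic subgroup of $H$ with compact quotient. We keep the standing hypotheses of \cite{BS}:
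\begin{enumerate}[label=\arabic*.]
\item $H^{nc}$ is semisimple;
\item $\int_G\log\|\Ad g\|\,d\mu(g)<\infty$.
\end{enumerate}
A closed set $Y\subseteq\Omega$ is a \emph{finite-volume homogeneous set} if its stabilizer in $G$ is transitive on $Y$ and preserves a probability measure $\nu_Y$ on it. Convergence of measures is tested on bounded continuous functions.

\begin{definition}
Let $\Gamma_0$ be the smallest closed normal subgroup of $\Gamma$ such that $S$ lies in a single coset of $\Gamma_0$. The measure $\mu$ is \emph{aperiodic} if $\Gamma_0=\Gamma$.
\end{definition}

The quotient $\Gamma/\Gamma_0$ is topologically cyclic, so $\Gamma_0\supseteq[\Gamma,\Gamma]$. For $g\in S$, the point $x_n$ is confined to $g^n\overline{\Gamma_0x}$. Our main theorem says that it equidistributes in this moving set.

\begin{thmx}[Asymptotics of the $n$-th step distribution]\label{thA}
For every $x\in\Omega$, there is a $\Gamma_0$-invariant ergodic probability measure $\nu_x$ with support $\overline{\Gamma_0x}$ such that, for any $g\in S$,
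\[
\mu^{*n}*\delta_x-g^n\nu_x\underset{n\to+\infty}{\longrightarrow}0 .
\]
In particular, $\mu^{*n}*\delta_x\to\nu_x$ if $\mu$ is aperiodic. If $H=H^{nc}$, then $\nu_x$ is the homogeneous measure on $\overline{\Gamma_0x}$.
\end{thmx}

The translation by $g^n$ cannot be omitted. If $G=\SL_2(\R)\times\R/\Z$, $\Lambda=\SL_2(\Z)$ and $\mu=\mu_1\otimes\delta_\theta$ with $\theta$ irrational, there is no convergence along any arithmetic progression. The order of the moment is optimal: for every $p<1$, Péneau and Sert \cite{PS} constructed a Zariski-dense walk on $\SL_d(\R)/\SL_d(\Z)$ with $\log\|g\|\in L^p(\mu)$ whose mass escapes.

In the setting of \cite[Theorem~C]{BS}, we deduce exactly when the averages can be dropped.

\begin{thmx}[Equidistribution without Cesàro averages]\label{thB}
Suppose $H=H^{nc}$. Let $x\in\Omega$ and $Y=\overline{\Gamma x}$.
\begin{enumerate}
\item The sequence $\mu^{*n}*\delta_x$ converges if and only if $\Gamma_0x$ is dense in $Y$. Its limit is then $\nu_Y$.
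\item If $H$ fixes no non-zero vector of $\g=\Lie G$, there is $p\geq1$ such that the sequence converges along each residue class modulo $p$. If moreover $Y$ is connected, it converges to $\nu_Y$.
\end{enumerate}
\end{thmx}

Item (ii) contains the qualitative theorem of \cite{BH2}, with a first moment in place of an exponential one. Our proof gives no rate, so it does not recover the effective results of \cite{BFLM,HS,BH2}.

The last statement extends \cite[Theorem~C]{BS} to groups $H$ that have compact factors or are disconnected. The limit need not be homogeneous in this case.

\begin{thmx}[Equidistribution of trajectories]\label{thC}
For every $x\in\Omega$, there is a $\Gamma$-invariant ergodic probability measure $\bar\nu_x$ with support $\overline{\Gamma x}$ such that
\begin{enumerate}
\item $\frac1n\sum_{k<n}\mu^{*k}*\delta_x\to\bar\nu_x$;
\item almost surely, $\frac1n\sum_{k<n}\delta_{g_k\cdots g_1x}\to\bar\nu_x$.
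\end{enumerate}
\end{thmx}

\subsection{Outline of the proofs}

A limit point $\nu_0$ of $\mu^{*n}*\delta_x$ may fail to be stationary, but it has an infinite past: there are limit points $\nu_n$ with $\nu_n=\mu*\nu_{n+1}$. Thus $\nu_0$ is the law at time $0$ of a walk started at time $-\infty$. Let $\nu_b$ be its conditional law given the past instructions $b=(b_1,b_2,\dots)$. Following Benoist and Quint \cite{BQ1,BQ2}, we look for unipotent invariance in the leafwise measures of $\nu_b$, and then apply Ratner's theorems and induct on the dimension.

Without stationarity, we cannot compare leafwise measures at different times. We therefore resample one block of instructions of fixed length, at depth $n$ in the past. This keeps the time equal to $0$, preserves the law of the process, and distorts the leaves by a bounded factor. If the leafwise measures had no invariance, two nearby points could separate under this operation only at a set of depths of small density. A covering argument then shows that $\nu_b$ has zero entropy. On the other hand, a large deviation estimate in which the large jumps are set aside shows that the entropy is positive.

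Changing the instructions at one place is in the spirit of \cite{EM,EL}, and converting positive entropy into invariance recalls the low entropy method \cite{Lin}. The classification of stationary measures is used only through the description of orbit closures in \cite{BQ3,BS}.

\bigskip
\noindent\textbf{Structure of the paper}

Section~\ref{Sec2} lists the results we import, and removes the compact factors by passing to affine actions. Section~\ref{Sec3} contains the estimates on linear walks. Section~\ref{Sec4} shows that limit measures avoid invariant subspaces and have positive entropy. Section~\ref{Sec5} carries out the drift argument. Section~\ref{Sec6} proves Theorems~\ref{thA}, \ref{thB} and \ref{thC}, and Section~\ref{Sec7} mentions some remaining questions.

\section{Reduction to affine models}\label{Sec2}

In this section we replace $\Omega$ by a space on which the linear part of the action has no compact factor and the starting point has a dense orbit. All groups are second countable, and $\cF_t$ is the $\sigma$-algebra generated by the instructions up to time $t$.

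\subsection{Known results}

\begin{theorem}[Bénard-de Saxcé \cite{BS}]\label{BS}
Assume hypotheses 1 and 2, and let $x\in\Omega$.
\begin{enumerate}
\item There are a compact set $K$, a non-increasing summable sequence $(q_j)$ and stopping times $0=\tau_0<\tau_1<\cdots$ such that
\begin{equation}\label{R}
x_{\tau_i}\in K\quad\text{and}\quad\PP(\tau_{i+1}-\tau_i\geq j\mid\cF_{\tau_i})\leq q_j\qquad(i\geq0,\ j\geq1).\tag{$\mathbf R$}
\end{equation}
\item Almost surely, the empirical measures $\frac1n\sum_{t<n}\delta_{x_t}$ form a tight family.
\item If $H=H^{nc}$, then $Y=\overline{\Gamma x}$ is a finite-volume homogeneous set, $\nu_Y$ is $\Gamma$-ergodic, and $\frac1n\sum_{t<n}\mu^{*t}*\delta_x\to\nu_Y$. These orbit closures form countably many orbits under the centralizer of $\Gamma$ in $G$.
\end{enumerate}
\end{theorem}

For (i), Proposition~4.6 and Lemma~3.5 of \cite{BS} establish the condition $(\mathbf{SD})$ of that paper for a power of $\mu$ and a relatively compact sublevel set, which may be enlarged to contain $x$. Lemma~2.3 of \cite{BS} then bounds the successive return times. Item (ii) is Theorem~A(ii) there, and (iii) is Theorem~C with Lemma~6.1. The trivial group $H$ is allowed in (iii), as one sees by taking a product with the action of $\SL_2(\Z)$ on $\SL_2(\R)/\SL_2(\Z)$.

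Under \eqref{R}, the probability that no $\tau_i$ lies in $[t-j,t]$ is at most $\sum_{s>j}q_s$. Hence \eqref{R} implies that $(\mu^{*t}*\delta_x)_{t\geq0}$ is tight.

Now let $N$ be a simply connected Lie group and $\Delta$ a lattice in $N$. Call a subgroup \emph{unipotent} if it is connected and its elements are $\Ad$-unipotent. For $y\in N/\Delta$, let $\cR(y)$ be the set of closed connected subgroups $R$ such that $Ry$ carries an $R$-invariant probability measure which is ergodic under some unipotent subgroup of $R$. Recall that orbits of finite volume are closed \cite[Theorem~1.13]{Rag}.

\begin{theorem}[Ratner \cite{Rat1,Rat2}]\label{Ratner}
The set $\cR(y)$ is countable. If $U$ is unipotent, then $\overline{Uy}=Ry$ for some $R\in\cR(y)$ containing $U$. Every $U$-invariant ergodic probability measure is the $R$-invariant measure on such an orbit closure.
\end{theorem}

\subsection{Models}

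A continuous action of a locally compact group $\Gamma$ on $N/\Delta$ is \emph{affine} if there is a continuous morphism $\Gamma\to\Aut(\kn)$, where $\kn=\Lie N$, such that $\gamma(e^vy)=e^{\gamma v}\gamma y$. A linear action is \emph{of non-compact type} if the Zariski closure of its image is Zariski connected and semisimple without compact factors, possibly trivial.

\begin{lemma}\label{closures}
Suppose $\Gamma$ acts affinely on $N/\Delta$, and its action on $\kn$ is of non-compact type. Each orbit closure $Y$ is a finite union of finite-volume orbits of a closed connected subgroup normalized by $\Gamma$, and its normalized volume $\nu_Y$ is $\Gamma$-invariant and ergodic. The orbit closures form countably many orbits under the connected subgroup with Lie algebra $\kn^\Gamma$.
\end{lemma}

\begin{proof}
Give a countable dense subgroup $\Gamma'$ of $\Gamma$ the discrete topology. The Lie group $\Gamma'\ltimes N$ is transitive on $N/\Delta$, and the stabilizers are lattices. The centralizer of $\Gamma'$ has Lie algebra $\kn^\Gamma$ and countably many components. Apply Theorem~\ref{BS}(iii) to a measure with support $\Gamma'$ and finite first moment.
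\end{proof}

\begin{definition}
Let $\Gamma$ be a locally compact group, topologically generated by the support $S$ of a probability measure $\mu$. A \emph{model} is a manifold $X$ with a continuous action of $\Gamma$ satisfying the following conditions.
\begin{enumerate}[label=(M\arabic*)]
\item For some open normal subgroup $\Gamma^\circ$ of finite index, $\Gamma/\Gamma^\circ$ permutes the connected components $X_i$ of $X$ simply transitively. Each $X_i$ is the quotient of a simply connected Lie group $N_i$ by a lattice $\Delta_i$. We write $\kn_y=\kn_i=\Lie N_i$ for $y\in X_i$.
\item $\Gamma$ acts continuously by automorphisms on the Lie algebra $\kn=\bigoplus_i\kn_i$, with $\gamma\kn_y=\kn_{\gamma y}$ and $\gamma(e^vy)=e^{\gamma v}\gamma y$ for $v\in\kn_y$. The action of $\Gamma^\circ$ on $\kn$ is of non-compact type, and $\mu$ has a finite first moment on $\kn$.
\item The walk satisfies \eqref{R} from every starting point.
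\end{enumerate}
A point of $X$ is \emph{generic} if its $\Gamma$-orbit is dense, that is, if its $\Gamma^\circ$-orbit is dense in its component.
\end{definition}

\begin{proposition}[Removing compact factors]\label{reduction}
Assume hypotheses 1 and 2, and let $x\in\Omega$. There exist a pair $(\hat\Gamma,\hat\mu)$, a continuous morphism $\hat\Gamma\to\Gamma$ sending $\hat\mu$ to $\mu$, a model $X$ for $(\hat\Gamma,\hat\mu)$, and a proper equivariant map $X\to\Omega$ sending a generic point to $x$.
\end{proposition}

\begin{proof}
Let $H_1$ be the identity component of $H^{nc}$ in the real topology, and $M$ that of the centralizer of $H_1$ in $H$. Both are normal in $H$. The group $H_1$ is semisimple without compact factors, $M$ is compact, and $MH_1$ is the identity component of $H$. A maximal compact subgroup of $H$ contains a finite subgroup $F$ meeting all components \cite[Chapter~6]{HM}. Set $H'=FH_1$, so that $H=MH'$.

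Lift $\mu$ by a Borel section to a measure $\hat\mu$ on the group
\[
\{(\gamma,h)\in\Gamma\times H':\ \Ad(\gamma)h^{-1}\in M\},
\]
and let $\hat\Gamma$ be the closed subgroup generated by its support. Let $\tilde G$ be the simply connected group with Lie algebra $\g$. The groups $\hat\Gamma$ and $M\ltimes\tilde G$ act on $M\times\Omega$ by
\begin{gather*}
(\gamma,h)\cdot(k,y)=(\Ad(\gamma)kh^{-1},\gamma y),\\
m\cdot(k,y)=(km^{-1},y),\qquad e^v\cdot(k,y)=(k,e^{kv}y)\qquad(m\in M,\ v\in\g).
\end{gather*}
The second group preserves the product of the Haar measures. It is transitive, with discrete stabilizers, on each of the finitely many components.

These formulas show that $(\gamma,h)$ conjugates $m$ to $hmh^{-1}$ and $e^v$ to $e^{hv}$. So the linear part of $(\gamma,h)$ on $\km\oplus\g$, where $\km=\Lie M$, is given by $h$ alone. It has a finite first moment because $M$ is compact. As $\Ad\Gamma$ is Zariski dense in $H$, the Zariski closure of the projection of $\hat\Gamma$ to $H'$ has dimension at least $\dim H-\dim M=\dim H_1$. Its Lie algebra is therefore $\Lie H_1$.

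Choose an open subgroup of finite index in $\hat\Gamma$ which preserves the components of $M\times\Omega$ and whose linear action is of non-compact type. Let $Y$ be the closure of the orbit of $\hat x=(1,x)$ under this subgroup, and $X_1$ the component of $\hat x$ in $Y$. Choose a smaller open subgroup $\Gamma^\circ$, normal of finite index in $\hat\Gamma$, which preserves $X_1$. By Lemma~\ref{closures}, $Y$ and $\overline{\Gamma^\circ\hat x}$ are closed submanifolds. Finitely many translates of the latter cover $Y$, so it equals $X_1$. Let $X$ be the disjoint union of the sets $\gamma X_1$ for $\gamma\in\hat\Gamma/\Gamma^\circ$. Conditions (M1) and (M2) hold by construction. The map $X\to\Omega$ is proper, so (M3) follows from Theorem~\ref{BS}(i).
\end{proof}

For a model $X$, write $\kn=\kl\oplus\kb$, where $\kl$ is the space of $\Gamma^\circ$-fixed vectors and $\kb$ is its invariant complement. Write $v=v_\kl+v_\kb$ accordingly. Let $L_i$ and $B_i$ be the connected subgroups of $N_i$ generated by $\kl\cap\kn_i$ and $\kb\cap\kn_i$. The actions of $L_i$ and $\Gamma^\circ$ on $X_i$ commute. Since $[\kl,\kb]\subseteq\kb$, the group $B_i$ is normal, hence closed and unimodular, and $N_i=L_iB_i$. We speak of \emph{$L$-orbits} and \emph{$B$-invariant measures} on $X$, these notions being understood component by component.

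Fix a $\Gamma$-invariant Euclidean norm on $\kl$. It gives right-invariant distances $d$ on the groups $L_i$, and a $\Gamma$-invariant distance along $L$-orbits
\begin{equation}\label{dL}
d_L(y,z)=\inf\{d(1,l):\ ly=z\}\in[0,+\infty].
\end{equation}

\section{Linear random walks}\label{Sec3}

This section describes what happens to a vector when one block of instructions is resampled. Fix a model with $\kb\neq0$. Until the end of Section~\ref{Sec5}, $H$ and $H^\circ$ denote the Zariski closures of $\Gamma$ and $\Gamma^\circ$ in $\GL(\kn)$. The sequence $b=(b_1,b_2,\dots)$ has law $\beta=\mu^{\otimes\N^*}$, and
\[
w_n=b_1\cdots b_n,\qquad b^{>n}=(b_{n+1},b_{n+2},\dots).
\]

\subsection{Norms, flags and large deviations}

Fix a maximal compact subgroup of $H$, with identity component $H^c$, a compatible Cartan subspace $\mathfrak a$, and a Weyl chamber. Let $W$ be an algebraic representation of $H$. Choose a Euclidean norm on $W$ for which the maximal compact subgroup is orthogonal and $\mathfrak a$ is symmetric. For $W=\kn$, take one that extends the norm of $\kl$. The function $\ell(h)=\log\max(\|h\|,\|h^{-1}\|)$ is $\mu$-integrable.

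The $H^\circ$-isotypic components $W^{(j)}$ are orthogonal and permuted by $H$. Let $W^{(0)}$ be the trivial one and $W'$ the sum of the others. Let $\|w\|_j\geq1$ be the norm of $w\in H$ on $W^{(j)}$. By the Cartan decomposition, it is also the norm of $w$ on any non-zero $H^\circ$-invariant subspace of $W^{(j)}$.

We view a \emph{flag} $\xi$ as a conjugate of the sum of the positive root spaces of $\Lie H$, and set $W_\xi=\{v\in W':\xi v=0\}$. For $j\neq0$, the spaces $W_\xi\cap W^{(j)}$ are the $H^c$-translates of the highest weight space of $W^{(j)}$, and they span $W^{(j)}$. This weight is non-zero because there is no compact factor. By the Iwasawa decomposition, each $w\in H$ restricts to a similarity on $W_\xi\cap W^{(j)}$.

We use two classical facts, due to Furstenberg, Guivarc'h-Raugi and Goldsheid-Margulis; see \cite[Chapters~4 and~10]{BQbook}.
\begin{enumerate}[label=(F\arabic*)]
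\item For some $k\geq1$, every non-zero $v\in W'$ satisfies $\int\log\frac{|\gamma v|}{|v|}\,d\mu^{*k}(\gamma)\geq4$.
\item There is a random flag $\xi(b)=w_n\xi(b^{>n})$ whose law gives no mass to proper algebraic subsets. Almost surely, for $j\neq0$, every limit point of the maps $w_n/\|w_n\|_j:W^{(j)}\to W$ has its image in $W_b:=W_{\xi(b)}$.
\end{enumerate}

A first moment does not give exponential large deviations. It does so outside an event which is the same for all vectors, and this will suffice.

\begin{lemma}[Large deviations]\label{LD}
There are $\kappa,C>0$ and events $\cG_n$, depending only on $b_1,\dots,b_n$, such that almost surely $\cG_n$ holds for all large $n$, and
\[
\PP\big(\cG_n\text{ and }|w_nv|\leq e^{\kappa n}|v|\big)\leq Ce^{-\kappa n}\qquad(v\in W'\smallsetminus\{0\},\ n\geq1).
\]
\end{lemma}

\begin{proof}
Take $k$ from (F1), and set $u_i=b_{(i-1)k+1}\cdots b_{ik}$ and $q=\lfloor n/k\rfloor$. Choose $D$ with $\E[\ell(u_1)\1_{\ell(u_1)>D}]<1$. Let $\cG_n$ be the event
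\[
\sum_{i\leq q}\ell(u_i)\1_{\ell(u_i)>D}+\sum_{qk<i\leq n}\ell(b_i)\leq q .
\]
It holds eventually by the law of large numbers. Apply to $v$ the incomplete block, and then $u_q,\dots,u_1$. The increment of the logarithm of the norm caused by $u_i$, multiplied by $\1_{\ell(u_i)\leq D}$, is bounded by $D$ and has conditional mean at least $3$. By Azuma's inequality, these truncated increments add up to more than $2q$ outside an event of probability at most $e^{-q/(8D^2)}$. If in addition $\cG_n$ holds, then $|w_nv|>e^q|v|$.
\end{proof}

The next lemma lets us use Zariski density with words of a single length.

\begin{lemma}\label{span}
For all large $k$ and all $s\in S^k$, the linear span of $S^k\cap s\Gamma^\circ$ in $\End(W)$ contains $sH^\circ$.
\end{lemma}

\begin{proof}
Let $A_k$ be the span of $S^k$ in $\End(W\otimes\R[\Gamma/\Gamma^\circ])$. For $g\in S$, both $gA_k$ and $A_kg$ lie in $A_{k+1}$, with equality once the dimension has stabilized. The closed subgroup $\{\gamma:\gamma A_k=A_k\}$ then contains $S^{-1}S$ and is normalized by $S$. So it contains $\Gamma_0$, and in particular $[\Gamma^\circ,\Gamma^\circ]$, which is Zariski dense in $H^\circ$. Thus $sH^\circ=H^\circ s\subseteq A_k$. Finally, distinct cosets of $\Gamma^\circ$ act on $\R[\Gamma/\Gamma^\circ]$ by linearly independent operators.
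\end{proof}

\subsection{Resampling a block}

For a given $b$, define norms on $W$ by
\[
|v|_n=\max_{c\in H^c}|w_nc\,w_n^{-1}v|\qquad(n\geq0).
\]
Since the $H^c$-translates of a highest weight space span its isotypic component, the Cartan decomposition gives
\begin{equation}\label{normeq}
|v|_n\asymp\max_j\|w_n\|_j\,|(w_n^{-1}v)^{(j)}|,
\end{equation}
with constants depending only on $W$. Hence, for some $C_1\geq1$,
\begin{equation}\label{norms}
|v|=|v|_0\leq|v|_n,\qquad|w_n^{-1}v|\leq C_1|v|_n,\qquad|v|_n\leq C_1e^{2\ell(b_n)}|v|_{n-1}.
\end{equation}

Fix $k$ such that Lemma~\ref{span} holds for $W$ and for $(W\otimes W)\oplus\R$. To \emph{resample $b$ at depth $n$}, replace $(b_{n+1},\dots,b_{n+k})$, whose product is denoted by $s$, with a fresh sample of $\mu^{\otimes k}$ conditioned on its product $s'$ lying in $s\Gamma^\circ$. Call $b'$ the new sequence, and set
\[
h_n=w_ns's^{-1}w_n^{-1}\in\Gamma^\circ .
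\]
The pair $(b,b')$ is exchangeable, and $h_nW_b=W_{b'}$.

\begin{lemma}\label{resample}
There are $r>0$ and functions $Q_n\geq1$ and $\eps_n\geq0$ of $(b,b')$, with $(Q_n)$ tight and $\eps_n\to0$ in probability, such that almost surely:
\begin{enumerate}
\item for $v\in W$, one has $|h_nv|\leq Q_n|v|_n$ and $\PP\big(|h_nv|\geq Q_n^{-1}|v|_n\bigm|b\big)\geq r$;
\item for $v\in W_b$, one has $Q_n^{-1}|v|\leq|h_nv|\leq Q_n|v|$;
\item for $v\in W'$, both $\dist(v,W_b)$ and $\dist(h_nv,W_{b'})$ are at most $\eps_n|v|_n$.
\end{enumerate}
\end{lemma}

\begin{proof}
The element $s's^{-1}$ preserves each $W^{(j)}$, so \eqref{normeq} gives
\begin{equation}\label{hn}
|h_n^{\pm1}v|_n\leq Ce^{\ell(s)+\ell(s')}|v|_n .
\end{equation}
This proves the upper bound in (i). Together with (F2), applied to $b$ and to $b'$, it also proves (iii).

Let $\Pi_j$ be the closure of the set of maps $w/\|w\|_j:W^{(j)}\to W$, for $w\in H$. An element $\pi$ of $\Pi_j$ vanishes on no non-zero $H^\circ$-invariant subspace. So for a unit vector $u\in s^{-1}W^{(j)}$, Lemma~\ref{span} shows that $\pi s'u\neq0$ with positive conditional probability. By compactness, $|\pi s'u|>r$ with conditional probability at least $r$, for some $r>0$ independent of $j,\pi,u$ and of the coset $s\Gamma^\circ$. Take $j$ realizing the maximum in \eqref{normeq}, $\pi=w_n/\|w_n\|_j$, and $u$ proportional to $s^{-1}(w_n^{-1}v)^{(j)}$. We get $|h_nv|\geq C^{-1}re^{-\ell(s)}|v|_n$ with conditional probability at least $r$. This completes (i).

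For $j\neq0$ and $\pi\in\Pi_j$, the restriction of $\pi$ to $W_\xi\cap W^{(j)}$ is a similarity, whose ratio vanishes only for $\xi$ in a proper algebraic subset. By (F2) and compactness, the probability that this ratio is less than $\eps$ at $\xi=\xi(b)$ tends to $0$ with $\eps$, uniformly in $\pi$. Since $\xi(b^{>n})$ is independent of $w_n$, the variables $\sup_{v\in W_b}|v|_n/|v|$ are tight. The same holds for $W_{b'}$, and (ii) follows from \eqref{hn}.
\end{proof}

As a first application, a linear walk coming from time $-\infty$ must sit on the fixed vectors.

\begin{lemma}\label{linear}
Let $p$ be a random vector in $W$ such that, for every $n$, the pair $(b^{>n},w_n^{-1}p)$ is independent of $(b_1,\dots,b_n)$. Then $p\in W^{(0)}$ almost surely.
\end{lemma}

\begin{proof}
After projecting, we may assume $p\in W'$, and we must show that $p=0$. The pair $(b',h_np)$ has the same law as $(b,p)$. By Lemma~\ref{resample}(i) the sequence $|p|_n$ is tight, so $p\in W_b$ by (iii).

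Suppose that for some $j$ the set $D=\{b:\PP(p^{(j)}\neq0\mid b)>0\}$ has positive measure. For $b\in D$, let $m(b)$ be the least median of $\log|p^{(j)}|$ conditionally on $b$ and on $p^{(j)}\neq0$. The conditional law of $p$ at $b'$ is the image under $h_n$ of its conditional law at $b$. Therefore $m(b')=m(b)+\log t_n$ on $D$, where $t_n$ is the ratio of the similarity $h_n$ on $W_b\cap W^{(j)}$. Now $b$ and $b'$ have the same law and share their first $n$ terms. Approximating $m$ by functions of finitely many coordinates, we see that $t_n\to1$ in probability on $D$. Since $\PP(D\mid b_1,\dots,b_n)\to\1_D$, there are deterministic values of the $w_n$ conditionally on which $t_n\to1$ in probability.

Along a subsequence, $w_n^{-1}W^{(j)}$ is a fixed component $W^{(i)}$, and $w_n/\|w_n\|_i$ tends to some $\pi\in\Pi_i$. The triple $(s,s',\xi)$, where $\xi=\xi(b^{>n+k})$, is independent of $w_n$, and its law does not depend on $n$. In the limit we find, for almost every such triple,
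\[
|\pi s'v|=|\pi sv|\neq0\qquad\text{for all non-zero }v\in W_\xi\cap s^{-1}W^{(i)}.
\]
Fix typical $s$ and $\xi$, and such a vector $v$. The function $\gamma\mapsto|\pi\gamma v|^2$ is a non-zero constant on $S^k\cap s\Gamma^\circ$, hence on $sH^\circ$ by Lemma~\ref{span}. This is impossible, because $v$ is a vector of non-zero weight and so $0\in\overline{H^\circ v}$.
\end{proof}

\section{Non-concentration of limit measures}\label{Sec4}

We keep a model $X$ with $\kb\neq0$, and fix a generic point $x$, with $K$, $(q_j)$ and $(\tau_i)$ as in \eqref{R}. Let $\cK$ be the set of limit points of $(\mu^{*t}*\delta_x)_{t\geq0}$. By tightness, $\cK$ is a compact set of probability measures, and $\mu*\cK=\cK$. We show in turn that these measures avoid the non-generic points, give no mass to $L$-orbits, and have positive entropy.

\subsection{Repulsion}

We apply Lemma~\ref{LD} to $W=\kn$, and fix $\eta\in(0,\frac12)$ with $\eta\,\E[\ell(b_1)]\leq\kappa/4$. Say that $b$ is \emph{$T$-regular} if, whenever $n\geq T$ and $(1-\eta)n\leq m\leq n$,
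\[
\cG_m\text{ holds}\qquad\text{and}\qquad\sum_{m<i\leq n+1}\ell(b_i)\leq\kappa m .
\]
By the law of large numbers, almost every $b$ is $T$-regular for large $T$. For $y\in X$, set $y_n=w_n^{-1}y$. Say that $(b,y)$ is \emph{$(T,M)$-recurrent} if, for every $n\in[T,M]$, some $m\in[(1-\eta)n,n]$ satisfies $y_m\in K$. For a small $\delta_0>0$, put
\[
O=\{v\in\kn:\ |v_\kl|<\delta_0,\ |v_\kb|<\delta_0\}.
\]

\begin{lemma}\label{repulsion}
Let $y\in X$ and $E\subseteq\kn$ be random, and set $E_m=w_m^{-1}E$. Suppose that for $m\leq M$ the pair $(y_m,E_m)$ is independent of $(b_1,\dots,b_m)$, and that $\card(E_m\cap O)\leq C_0$ when $y_m\in K$. Let $A_m$ be the event that $y_m\in K$, that $\cG_m$ holds, and that $0<|w_mu_\kb|\leq e^{\kappa m}|u_\kb|$ for some $u\in E_m\cap O$.
\begin{enumerate}
\item $\PP(A_m\mid y_m,E_m)\leq CC_0e^{-\kappa m}$.
\item Suppose $b$ is $T$-regular and $(b,y)$ is $(T,M)$-recurrent. If some $v\in E$ satisfies $w_n^{-1}v\in O$ for all $0\leq n\leq T$ but not for all $n\leq M$, then $A_m$ holds for some $m\in[T/2,M]$.
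\end{enumerate}
\end{lemma}

\begin{proof}
Item (i) is a union bound in Lemma~\ref{LD}. For (ii), let $n+1$ be the first index with $w_{n+1}^{-1}v\notin O$. As $\Gamma$ is isometric on $\kl$, we have $|w_{n+1}^{-1}v_\kb|\geq\delta_0$. Take $m\in[(1-\eta)n,n]$ with $y_m\in K$, and let $u=w_m^{-1}v$. By regularity, $e^{\kappa m}|u_\kb|\geq\delta_0>|w_mu_\kb|$.
\end{proof}

To apply this to the walk at time $t$, extend the instructions to an i.i.d.\ sequence indexed by $\Z$, and take $b=(g_t,g_{t-1},\dots)$, $y=x_t$ and $M=t$. Suppose that $(T,t)$-recurrence fails at the index $n$. The last $\tau_i\leq t-n$ then satisfies
\begin{equation}\label{gap}
t-\tau_i\geq T\qquad\text{and}\qquad\tau_{i+1}-\tau_i\geq\eta(t-\tau_i).
\end{equation}
Summing over the values of $t-\tau_i$, we get, uniformly in $t$,
\begin{equation}\label{recprob}
\PP\big((T,t)\text{-recurrence fails}\big)\leq\sum_{j\geq T}q_{\lceil\eta j\rceil}\underset{T\to+\infty}{\longrightarrow}0 .
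\end{equation}

The next statement is the counterpart for models of \cite[Theorem~B$'$]{BS}.

\begin{proposition}\label{generic}
The set of non-generic points has measure zero
\begin{enumerate}
\item for every $\nu\in\cK$;
\item almost surely, for every limit point of the measures $\frac1n\sum_{t<n}\delta_{x_t}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $Y\subsetneq X_i$ be a $\Gamma^\circ$-orbit closure. Its translates by $L_i$ are sets of the same kind. By Lemma~\ref{closures} and the Lindelöf property, it suffices to prove that $UY$ is negligible for some neighborhood $U$ of $1$ in $L_i$.

Let $\kt$ be a $\Gamma^\circ$-invariant complement in $\kn_i$ to the Lie algebra of the stabilizer of $Y$. For $z\in\gamma X_i$, set
\[
E(z)=\{v\in\gamma\kt:\ e^vz\in\gamma Y\}.
\]
This is well defined and $\Gamma$-equivariant. If $\delta_0$ is small, the map $(v,z)\mapsto e^{-v}z$ on $\kt\times Y$ is a local diffeomorphism near $(\kt\cap\overline O)\times Y$, and it is proper on that set. So $\card(E(z)\cap O)$ is bounded for $z\in K$. Moreover, for $\eps>0$, the set
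\[
P_\eps=\{z\in X:\ \text{some }v\in E(z)\cap O\text{ has }|v_\kb|<\eps\}
\]
is open and contains a set $UY$ independent of $\eps$. As $x$ is generic, every $u$ in the finite set $E(x)\cap O$ has $u_\kb\neq0$.

Apply Lemma~\ref{repulsion} at time $t$ with $E=E(x_t)$, and call $A_{t,m}$ the resulting events. If $t$ is large and $x_t\in P_\eps$, one of the following holds:
\begin{enumerate}[label=(\alph*)]
\item $b$ is not $T$-regular, or $\sum_{n\leq T}\ell(b_n)>\log(\delta_0/\eps)$;
\item $(b,x_t)$ is not $(T,t)$-recurrent;
\item $A_{t,m}$ holds for some $m\in[T/2,t]$.
\end{enumerate}
Indeed, the only case not covered by the lemma is that of a vector remaining in $O$ up to $n=t$. It comes from some $u\in E(x)\cap O$, and $A_{t,t}$ holds as soon as $e^{\kappa t}|u_\kb|\geq\delta_0$. Choosing $T$ large and then $\eps$ small makes the three probabilities small, uniformly in $t$. This proves (i).

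For (ii), we bound the upper density of the times $t$ of each type. For (a), Birkhoff's theorem applies. By \eqref{gap}, the number of $t\leq n$ of type (b) is at most $\eta^{-1}\sum_{i\leq n}d_i\1_{d_i\geq\eta T}$, where $d_i=\tau_{i+1}-\tau_i$. By \eqref{R}, the $d_i$ can be coupled below integrable i.i.d.\ variables, so this density tends to $0$ as $T\to+\infty$.

For (c), put $Z_{t,m}=\1_{A_{t,m}}-\PP(A_{t,m}\mid\cF_{t-m})$. The variables $Z_{t,m}$ and $Z_{t',m}$ are orthogonal if $|t-t'|\geq m$, so
\[
\Big\|\sum_{t\leq n}\ \sum_{T/2\leq m\leq t}Z_{t,m}\Big\|_{L^2}\leq\sum_{m\geq1}(2mnCC_0e^{-\kappa m})^{1/2}=O(\sqrt n).
\]
By Borel-Cantelli, this double sum is almost surely $o(n)$ when $n$ runs through the squares. Hence the times of type (c) have upper density at most $CC_0\sum_{m\geq T/2}e^{-\kappa m}$.
\end{proof}

\subsection{Orbits of the centralizer}

For stationary measures, one rules out atoms by considering those of maximal mass. We maximize over all of $\cK$ instead.

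\begin{proposition}\label{noL}
Every $\nu\in\cK$ gives mass zero to every $L$-orbit.
\end{proposition}

\begin{proof}
Set $D(y)=\{e^vy:\ v\in\kl\cap\kn_y,\ |v|\leq1\}$, so that $\gamma D(y)=D(\gamma y)$. The function $(\nu,y)\mapsto\nu(D(y))$ is upper semicontinuous on $\cK\times X$ and vanishes at infinity. If the proposition fails, it has a maximum $a>0$. Let $\cM\subseteq X$ be the projection of the set of maximizers, a compact set.

Suppose $\nu(D(y))=a$, and write $\nu=\mu^{*n}*\nu'$ with $\nu'\in\cK$. By maximality and semicontinuity, $\nu'(D(\gamma^{-1}y))=a$ for all $\gamma\in S^n$. In particular $S^{-1}\cM\subseteq\cM$. Fix an integer $m>1/a$. Given $\gamma_1,\dots,\gamma_m\in S^n$, two of the sets $D(\gamma_p^{-1}y)$ must meet. So for $y\in\cM\cap X_i$ there are $p\neq q$ such that
\begin{equation}\label{return}
\gamma_p\gamma_q^{-1}\in\Gamma^\circ\qquad\text{and}\qquad\gamma_p\gamma_q^{-1}y\in L'y,
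\end{equation}
where $L'\subseteq L_i$ is a compact set independent of $n$ and $y$.

We claim that a convergent sequence $y_j\to y$ in $\cM\cap X_i$ also converges for $d_L$. Otherwise, after extraction, $y_j=e^{v_j}l_jy$, where $l_j\to1$ in $L_i$, $v_j\to0$ in $\kb\smallsetminus\{0\}$, and $v_j/|v_j|\to v$. Apply Lemma~\ref{LD} to the image of $\mu$ under inversion and then to $\mu$. For large $n$, independent samples $\gamma_1,\dots,\gamma_m$ of $\mu^{*n}$ satisfy with high probability
\begin{equation}\label{expand}
|\gamma_p\gamma_q^{-1}v|>\max_{l\in L'}\|\Ad l\|\qquad\text{for all }p\neq q.
\end{equation}
Fix such elements. After a further extraction, \eqref{return} gives a single $\gamma=\gamma_p\gamma_q^{-1}$ with $\gamma y_j=l_j'y_j$, $l_j'\to l'$ in $L'$, and $\gamma y=l'y$. This reads
\[
e^{\gamma v_j}\,l_j\,(l'y)=e^{\Ad(l_j')v_j}\,(l_j'l_jl'^{-1})\,(l'y).
\]
The coordinates $(u,l)\mapsto e^ul(l'y)$ on $(\kb\cap\kn_i)\times L_i$ are injective near $(0,1)$, so $\gamma v_j=\Ad(l_j')v_j$ for large $j$. Thus $\gamma v=\Ad(l')v$, contradicting \eqref{expand}.

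By the claim, $\cM$ has empty interior and is compact for the distance $\min(1,d_L)$. An isometry that maps a compact metric space into itself is onto, so $\cM$ is $\Gamma$-invariant. Its points are therefore non-generic, and so are their $L$-translates. Proposition~\ref{generic} now gives $a=0$, a contradiction.
\end{proof}

\subsection{Entrance laws and positive entropy}

\begin{definition}
An \emph{entrance law} is a sequence $(\nu_n)_{n\geq0}$ of probability measures on $X$ with $\nu_n=\mu*\nu_{n+1}$. It is \emph{admissible} if $\nu_n\leq C\nu_n'$ for all $n$, where $C$ is a constant and $(\nu'_n)$ is an entrance law with all its terms in $\cK$.
\end{definition}

Every element of $\cK$ is the initial term of an admissible entrance law. Given an entrance law, the martingale $w_n\nu_n$ converges almost surely to a probability measure $\nu_b$, with mean $\nu_0$. Put
\[
\rho=\int\delta_b\otimes\nu_b\,d\beta(b).
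\]
We mark with a superscript $[n]$ the objects attached to the shifted law $(\nu_{n+m})_{m\geq0}$. Then $\nu_b=w_n\nu^{[n]}_{b^{>n}}$. In other words, if $(b,y)$ has law $\rho$,
\begin{equation}\label{markov}
(b^{>n},y_n)\text{ has law }\rho^{[n]}\text{ and is independent of }(b_1,\dots,b_n).
\end{equation}
In particular, the resampled pair $(b',h_ny)$ again has law $\rho$.

Call an event \emph{remote} if, for every $n$, it is determined by $(b^{>n},y_n)$ up to a null set. Conditioning $\rho$ on a remote event of positive probability preserves the independence in \eqref{markov} and the law of $b$. The conditioned measure is thus attached to a new entrance law, which is admissible if the first one was.

\begin{proposition}[Positive entropy]\label{entropy}
Fix $\delta_0$ small, and set
\[
O_T(b,y)=\{e^vy:\ v\in\kn_y,\ w_n^{-1}v\in O\text{ for }0\leq n\leq T\}.
\]
For an admissible entrance law, $\rho$-almost surely, $\nu_b(O_T(b,y))\leq e^{-\kappa T/4}$ for all large $T$.
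\end{proposition}

\begin{proof}
By domination, it is enough to prove the bound $e^{-\kappa T/3}$ when all $\nu_n$ lie in $\cK$. The law of $(y_M,\dots,y_0)$ is then a limit of laws of $(x_{t-M},\dots,x_t)$. Failure of $(T,M)$-recurrence is an open condition on these points, so its probability obeys the bound \eqref{recprob}. Let $Z_T$ be the event that $b$ is $T$-regular and that $(b,y)$ is $(T,M)$-recurrent for all $M$. These events increase to a set of full measure.

Let $M\geq T$, and let $z$ have law $\nu_M$ and be independent of $(b,y)$. Set $E=\{v\in\kn_y:e^vy=w_Mz\}$. As $\exp$ is injective on $O$, the number $\card(E_m\cap O)$ is bounded when $y_m$ stays in a compact set. Lemma~\ref{repulsion} gives
\begin{equation}\label{finiteM}
\int_{Z_T}(w_M\nu_M)(O_T(b,y))\,d\rho\leq C'e^{-\kappa T/2}+\PP\big(\exists u\in E_M\cap O:\ w_Mu\in O\big),
\end{equation}
with $C'$ independent of $T$ and $M$.

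The last term tends to $0$ as $M\to+\infty$. Indeed, given $\eps>0$, choose a compact set $K'$ of mass at least $1-\eps$ for all elements of $\cK$. By Proposition~\ref{noL} and the compactness of $\cK\times K'$, there is $\eps'>0$ such that
\[
\nu\{e^uy':\ u\in\kn_{y'},\ |u_\kl|\leq\delta_0,\ |u_\kb|\leq\eps'\}\leq\eps\qquad(\nu\in\cK,\ y'\in K').
\]
So, outside an event of probability $2\eps$, the set $E_M\cap O$ has bounded cardinality and its elements satisfy $|u_\kb|>\eps'$. This set is independent of $w_M$. By Lemma~\ref{LD}, its image under $w_M$ misses $O$ with probability tending to $1$.

The set $O_T(b,y)$ is open, so Fatou's lemma and \eqref{finiteM} yield
\[
\int_{Z_T}\nu_b(O_T(b,y))\,d\rho\leq C'e^{-\kappa T/2}.
\]
We conclude with Markov's inequality and the Borel-Cantelli lemma.
\end{proof}

\section{Invariance of limit measures}\label{Sec5}

We now prove the statement on which the main theorems rest.

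\begin{theorem}\label{invariance}
Let $X$ be a model and $x$ a generic point. The initial term of every admissible entrance law is $B$-invariant. In particular, so is every limit point of $\mu^{*t}*\delta_x$.
\end{theorem}

There is nothing to prove if $\kb=0$. We assume $\kb\neq0$ and fix an admissible entrance law.

\subsection{Leafwise measures}

Let $V_b$ be the space $W_b$ for $W=\kn$. It is the intersection of the subalgebra annihilated by $\xi(b)$ with the sum of the positive eigenspaces of a diagonalizable derivation. Hence it is a subalgebra of $\mathrm{ad}$-nilpotent elements. The Campbell-Hausdorff law makes $V_b\cap\kn_i$ a nilpotent group, which acts on $X_i$ with discrete stabilizers.

We use the leafwise measures of such actions, as constructed in \cite[Section~4]{BQ1}. To $\rho$-almost every $(b,y)$ is attached a Radon measure $\sigma(b,y)$ on $V_b\cap\kn_y$, defined up to a positive factor, with $0$ in its support. Through $v\mapsto e^vy$, it gives the conditional measures of $\nu_b$ on pieces of orbits, and this characterizes it almost everywhere. On a set of full measure,
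\begin{equation}\label{shift}
\sigma(b,y)=\sigma(b,e^vy)\cdot v ,
\end{equation}
where the dot is right translation. All such equalities are up to a factor. The map $\sigma$ is jointly measurable, since a Borel choice of elements of $H^c$ identifies all the $V_b$ with one group.

By uniqueness, $\sigma(b,y)=(w_n)_*\sigma^{[n]}(b^{>n},y_n)$. Using this at the index $n+k$, we get almost surely
\begin{equation}\label{equiv}
\sigma(b',h_ny)=(h_n)_*\sigma(b,y).
\end{equation}
Let $J(b,y)$ be the identity component of the closed group $\{v:\sigma(b,y)\cdot v=\sigma(b,y)\}$, which we call the stabilizer of $\sigma(b,y)$. The next lemma is the argument of \cite[Section~4]{BQ1}, which we recall for nilpotent groups.

\begin{lemma}\label{Jinv}
The conditional law of $y$, given $b$ and $J=J(b,y)$, is almost surely invariant under $e^J$.
\end{lemma}

\begin{proof}
Fix $b$ and a component of $X$, and use multiplicative notation. Extend $\sigma$ to whole orbits by \eqref{shift}. Right translation by $j\in J(y)$ multiplies a representative of $\sigma(y)$ by a character $\chi_y(j)$. We have $J(uy)=uJ(y)u^{-1}$ and $\chi_{uy}(uju^{-1})=\chi_y(j)$.

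Given a Borel choice $J\mapsto j(J)\in J$, consider the bijection $\Phi(y)=j(J(y))y$. In the coordinate $u\mapsto uy$, it preserves each coset $uJ(y)$ and acts on it by a translation. The conditional measures of $\sigma(y)$ on these cosets are Haar measures multiplied by a character, and $J(y)$ is unimodular. So the Jacobian of $\Phi$ along the leaves, hence for $\nu_b$, is $\chi_y(j(J(y)))^{-1}$. This function is $\Phi$-invariant and $\nu_b$ is finite, so it equals $1$ almost everywhere. Thus $\Phi$ preserves both $\nu_b$ and the function $J$. Apply this to countably many choices whose values are dense in every $J$.
\end{proof}

\subsection{Drift at a fixed time}

\begin{proposition}\label{drift}
Almost surely, $J(b,y)\neq\{0\}$.
\end{proposition}

\begin{proof}
The event $J=\{0\}$ is remote. If it has positive probability, we may condition on it and assume that the stabilizer of $\sigma(b,y)$ is almost surely discrete. We shall contradict Proposition~\ref{entropy}. Let $r,Q_n,\eps_n$ be given by Lemma~\ref{resample} for $W=\kn$, and let $\theta>0$ be small.

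\medskip
\noindent\underline{Step 1: choice of constants.}
Normalize the $\sigma(b,y)$ to give integral $1$ to a fixed non-negative function in $C_c(\kn)$ that is positive at $0$, and use the vague topology. By Lusin's theorem, there are $\eps>0$ and a compact set $\cL$ with $\rho(\cL)>1-r\theta/10$ on which:
\begin{itemize}
\item $V_b$ and $\sigma(b,y)$ are continuous, $0$ is in the support of $\sigma(b,y)$, and \eqref{shift} holds;
\item the stabilizer of $\sigma(b,y)$ has no element with $0<|v|\leq\eps$.
\end{itemize}
Choose $Q\geq1$ such that $\PP(Q_n>Q)\leq r\theta/10$ and $\PP(C_1e^{2\ell(b_n)}>Q)\leq\theta/5$ for all $n$.

Since $H$ acts by automorphisms, $|[u,v]|_n\leq C|u|_n|v|_n$ with $C$ independent of $b$ and $n$. By the Campbell-Hausdorff formula, every small enough $\delta>0$ satisfies
\begin{equation}\label{BCH}
|\log(e^ve^{-u})|_n\leq2|v-u|_n\qquad\text{whenever }|u|_n,|v|_n\leq\delta .
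\end{equation}
Fix such a $\delta$ with $Q^2\delta\leq\min(1,\eps)$ and $C_1\delta<\delta_0$.

There is $\delta'>0$ for which the following configuration is impossible: four points $(b,y)$, $(b,z)$, $(b',y')$, $(b',z')$ of $\cL$, a linear isomorphism $A:V_b\to V_{b'}$ with $\|A^{\pm1}\|\leq Q$, and vectors $v\in\kn_y$, $v'\in\kn_{y'}$ such that
\begin{equation}\label{config}
\begin{gathered}
\sigma(b',y')=A_*\sigma(b,y),\qquad\sigma(b',z')=A_*\sigma(b,z),\\
z=e^vy,\quad|v|\leq\delta',\qquad z'=e^{v'}y',\quad\delta/Q\leq|v'|\leq\eps,\quad\dist(v',V_{b'})\leq2\delta'.
\end{gathered}
\end{equation}
Otherwise, letting $\delta'\to0$ and using compactness, we would obtain such a configuration with $z=y$ and $v'\in V_{b'}$. Then $\sigma(b',y')=\sigma(b',e^{v'}y')$. By \eqref{shift}, $v'$ would stabilize $\sigma(b',y')$, contrary to the choice of $\eps$. We may take $\delta'\leq\delta$.

\medskip
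\noindent\underline{Step 2: points do not separate at good depths.}
Say that $n$ is \emph{good} for $(b,y)$ if $C_1e^{2\ell(b_n)}\leq Q$ and if, with conditional probability greater than $1-r/2$, resampling at depth $n$ gives
\begin{equation}\label{good}
(b',h_ny)\in\cL,\qquad\sigma(b',h_ny)=(h_n)_*\sigma(b,y),\qquad Q_n\leq Q,\qquad\eps_n\leq\delta'.
\end{equation}
Recall that $(b',h_ny)$ has law $\rho$. By \eqref{equiv} and Markov's inequality, each large $n$ is bad with probability at most $\frac\theta5+\frac2r\cdot\frac{3r\theta}{10}=\frac{4\theta}5$.

Let $(b,y),(b,z)\in\cL$, with $z=e^vy$ and $|v|\leq\delta'$. We claim that if $n$ is good for both points, then
\begin{equation}\label{trap}
|v|_{n-1}\leq\delta\ \Longrightarrow\ |v|_n\leq\delta .
\end{equation}
If not, \eqref{norms} gives $\delta<|v|_n\leq Q\delta$. The law of the resampling depends only on $b$. By Lemma~\ref{resample}(i), some $b'$ satisfies \eqref{good} for both $y$ and $z$, together with $|h_nv|\geq|v|_n/Q$. The vector $v'=h_nv$ then satisfies
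\[
\delta/Q\leq|v'|\leq Q^2\delta\leq\eps,\qquad\dist(v',V_{b'})\leq|v_\kl|+\eps_n|v_\kb|_n\leq2\delta'.
\]
With $y'=h_ny$, $z'=h_nz$ and $A=h_n|_{V_b}$, this is the configuration \eqref{config}. The claim follows.

\medskip
\noindent\underline{Step 3: counting.}
Below, $o(1)$ denotes quantities that are independent of $T$ and tend to $0$ with $\theta$. Let $I(b,y)$ be the set of bad depths in $[1,T]$. For large $T$ its expected size is at most $\theta T$, so $\card I(b,y)\leq\sqrt\theta\,T$ with probability at least $1-\sqrt\theta$. By the law of large numbers, with probability tending to $1$,
\[
\sum_{n\leq T}\ell(b_n)\1_{\ell(b_n)>\theta^{-1/4}}\leq o(1)T.
\]
Combine these facts with Proposition~\ref{entropy}. For each large $T$ we find a typical $b$ and a set $Z\subseteq X$ with $\nu_b(Z)\geq\frac12$, such that every $y\in Z$ satisfies
\begin{equation}\label{Z}
(b,y)\in\cL,\qquad\sum_{n\in I(b,y)}(1+\ell(b_n))\leq o(1)T,\qquad\nu_b(O_T(b,y))\leq e^{-\kappa T/4}.
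\end{equation}

Cut the projection of $\cL$ to $X$ into $C(\theta)$ small pieces. In each piece, write the points as $y=\tilde yy_*$, with $y_*$ fixed and $\tilde y\in N_i$ close to $1$, so that $v(y,z)=\log(\tilde z\tilde y^{-1})$ always has norm at most $\delta'$. Partition $Z$ according to these pieces and to the set $I=I(b,y)$. This gives at most $C(\theta)e^{o(1)T}$ cells.

We refine the cells successively for $n=1,\dots,T$, so that after stage $n$ any two points of a cell satisfy $|v(y,z)|_n\leq\delta$. This holds for $n=0$. If $n\notin I$, no subdivision is needed, by \eqref{trap}. If $n\in I$, pick $y^*$ in the cell. The vectors $v(y^*,y)$ lie in the ball of radius $\delta$ for $|\cdot|_{n-1}$. Cut this ball into sets of $|\cdot|_{n-1}$-diameter at most $\delta/(2C_1e^{2\ell(b_n)})$. By \eqref{BCH} and \eqref{norms}, the corresponding subcells have the required property. A volume comparison shows that $e^{C_2(1+\ell(b_n))}$ sets suffice, where $C_2$ depends only on $C_1$ and $\dim\kn$.

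By \eqref{Z}, we end with at most $C(\theta)e^{o(1)T}$ cells. By \eqref{norms}, each of them lies in $O_T(b,y)$ for any of its points $y$. Therefore
\[
\tfrac12\leq\nu_b(Z)\leq C(\theta)\,e^{o(1)T}e^{-\kappa T/4}.
\]
This is false if $\theta$ is small and $T$ is large.
\end{proof}

\subsection{From unipotent invariance to $B$-invariance}

\begin{proof}[Proof of Theorem~\ref{invariance}]
We argue by induction on $\dim X$. By Proposition~\ref{drift}, $U=e^{J(b,y)}$ is a non-trivial unipotent subgroup of the group $N_i$ acting on the component of $y$. Decompose the conditional measures of Lemma~\ref{Jinv} into $U$-ergodic components, and let $\alpha(b,y)$ be the component of $y$. By Theorem~\ref{Ratner}, almost surely $\alpha(b,y)$ is the invariant measure on $\overline{Uy}=Ry$, where $U\subseteq R=R(b,y)\in\cR(y)$. The construction is canonical, so
\begin{equation}\label{alpha}
\alpha(b,y)=w_n\,\alpha^{[n]}(b^{>n},y_n).
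\end{equation}

\medskip
\noindent\underline{Step 1: $R$ is normalized by $\Gamma^\circ$.}
Measure the volume of orbits with the right-invariant metrics given by the norm of $\kn$. Let $\pm\omega$ be the two vectors of the line $\bigwedge^{\dim R}\Lie R$ with norm $\vol(Ry)$, and set $p(b,y)=\omega\otimes\omega\in(\bigwedge^*\kn)^{\otimes2}$. An element $\gamma\in\Gamma$ multiplies the volume of $Ry$ by $|\gamma\omega|/|\omega|$. So \eqref{alpha} gives $p(b,y)=w_np^{[n]}(b^{>n},y_n)$. By \eqref{markov} and Lemma~\ref{linear}, $p(b,y)$ is fixed by $\Gamma^\circ$. Thus $\Gamma^\circ$ normalizes $R$ and preserves the volume of $R$-orbits.

\medskip
\noindent\underline{Step 2: $R$ is normal in $N_i$.}
The function $z\mapsto\vol(Rz)$ is lower semicontinuous on $X_i$, because injectivity of the orbit map on a given compact subset of $R$ is an open condition on $z$. It is $\Gamma^\circ$-invariant, and $y$ is almost surely generic by Proposition~\ref{generic}. Hence all $R$-orbits in $X_i$ have finite volume, and are closed.

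For $a\in N_i$, Theorem~\ref{Ratner} now gives $R_a\in\cR(y)$ with $\overline{Uay}=aR_ay$ and
\[
U\subseteq aR_aa^{-1}\subseteq R .
\]
Since $\cR(y)$ is countable, $R_a$ equals a fixed group $R_*$ for a set of $a$ of positive Haar measure. The conditions $\Lie U\subseteq\Ad(a)\Lie R_*\subseteq\Lie R$ are analytic in $a$, so they hold on all of $N_i$. At $a=1$ they show that the closed set $R_*y$ contains $\overline{Uy}=Ry$, so $R_*=R$. The second inclusion then says that $R$ is normal.

\medskip
\noindent\underline{Step 3: induction.}
The $\Gamma$-translates of $R(b,y)$ form a family $\mathbf R=(R_i)$ of non-trivial normal subgroups $R_i\subseteq N_i$ with finite-volume orbits. A normal subgroup in $\cR(y)$ belongs to $\cR(z)$ for all $z$ in the same component, so $\mathbf R$ takes countably many values. By \eqref{alpha}, each value defines a remote event. Conditioning on these events, we may assume that $\mathbf R$ is constant. Then $\nu_0=\int\alpha(b,y)\,d\rho$ is invariant under $R_i$ on each $X_i$.

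The group $R_i\Delta_i$ is closed with identity component $R_i$. So the disjoint union $X'$ of the spaces $N_i/R_i\Delta_i$ is a model of smaller dimension. The point $x$ projects to a generic point, and $(\nu_n)$ projects to an admissible entrance law. By induction, the projection of $\nu_0$ is invariant under the images of the $B_i$. An $\mathbf R$-invariant measure is determined by its projection to $X'$, and the $B_i$ preserve the class of such measures. Hence $\nu_0$ is $B$-invariant.
\end{proof}

\section{Equidistribution}\label{Sec6}

Theorem~\ref{invariance} reduces the problem to a random walk on a compact group. We first draw the conclusions on a model, and then return to $\Omega$. Let $m_X$ be the average of the Haar probability measures on the components of $X$.

\begin{proposition}\label{model}
Theorem~\ref{thA}, without its last sentence, and Theorem~\ref{thC} hold for a generic point $x$ of a model $X$, provided its empirical measures are almost surely tight. Moreover $\bar\nu_x=m_X$, and $\nu_x$ is a $B$-invariant limit point of $\mu^{*t}*\delta_x$.
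\end{proposition}

\begin{proof}
\underline{The isometric factor.}
Set $\Delta_i'=\overline{B_i\Delta_i}$, and let $\bar X$ be the disjoint union of the spaces $N_i/\Delta_i'$. The fibers of $X\to\bar X$ are the closures of the $B$-orbits, so $\Gamma$ acts on $\bar X$. As $\Delta_i$ is a lattice in $\Delta_i'$ \cite[Lemma~1.6]{Rag}, the fiber over $z\in\bar X$ carries a homogeneous probability measure $m_z$, which depends continuously on $z$.

A $B_i$-invariant measure on $X_i$ lifts to a Radon measure on $N_i$ which is right-invariant under $\Delta_i$. It is also right-invariant under $B_i$, a unimodular normal subgroup, and hence under $\Delta_i'$. So every $B$-invariant probability measure $\nu$, with projection $\bar\nu$, satisfies
\begin{equation}\label{lift}
\nu=\int_{\bar X}m_z\,d\bar\nu(z).
\end{equation}
In particular $\gamma m_z=m_{\gamma z}$.

The group $B_i$ acts trivially on $N_i/\Delta_i'$, so $L_i$ acts transitively. Formula \eqref{dL} thus defines a complete Riemannian distance on each component of $\bar X$, and $\Gamma$ acts by isometries. It also preserves a finite measure of full support, so its orbits are relatively compact: otherwise there would be infinitely many disjoint balls of equal measure. The closure $\Theta$ of $\Gamma$ in the isometry group is therefore compact. Let $\Theta_0$ be the closure of the image of $\Gamma_0$, with Haar probability measure $m_{\Theta_0}$, and let $\bar x$ be the image of $x$. We define
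\[
\nu_x=\int_{\Theta_0}m_{c\bar x}\,dm_{\Theta_0}(c).
\]

\medskip
\noindent\underline{Convergence in law.}
On $\Theta$, we have
\begin{equation}\label{KI}
\mu^{*t}-\delta_{g^t}*m_{\Theta_0}\to0 .
\end{equation}
This is the theorem of Kawada and Itô \cite{KI}, and can be checked in each irreducible unitary representation $\pi$. If $\pi$ is trivial on $\Theta_0$, both terms act as $\pi(g)^t$. Otherwise $\pi(m_{\Theta_0})=0$, and $\pi(\mu)$ has spectral radius less than $1$. Indeed, an eigenvector for an eigenvalue of modulus $1$ would be an eigenvector of every element of $S$ for that same eigenvalue, making $\pi$ trivial on $\Theta_0$.

Take any subsequence along which $\mu^{*t}*\delta_x\to\nu$ and $g^t$ converges in $\Theta$. By Theorem~\ref{invariance}, $\nu$ is $B$-invariant. By \eqref{lift} and \eqref{KI}, $g^t\nu_x\to\nu$ along the same subsequence. Hence $\mu^{*t}*\delta_x-g^t\nu_x\to0$. There are also times $t_j\to+\infty$ with $g^{t_j}\to1$ in $\Theta$. Along them $\mu^{*t_j}*\delta_x\to\nu_x$, and $g^{t_j}\in\Gamma^\circ$ eventually.

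\medskip
\noindent\underline{Support and ergodicity.}
Say $x\in X_1$. The group $\Gamma_1=\Gamma_0\cap\Gamma^\circ$ contains $[\Gamma^\circ,\Gamma^\circ]$, so it has the same Zariski closure as $\Gamma^\circ$ on $\kn$. By Lemma~\ref{closures}, $Y=\overline{\Gamma_1x}$ is a finite union of finite-volume orbits of a connected group $R$. By Zariski density and semisimplicity, $\Gamma^\circ$ normalizes $R$ and preserves the volume of its orbits.

The restriction of $\mu^{*t_j}*\delta_x$ to $X_1$ is carried by $g^{t_j}Y$, a union of $R$-orbits of constant total volume. In a small neighborhood of $x$ foliated by pieces of $R$-orbits, it is thus carried by a bounded number of pieces. The same is then true of $\nu_x$, whose support contains $B_1x$. It follows that $B_1\subseteq R$. So the average of the measures $\gamma\nu_Y$, for $\gamma\in\Gamma_0/\Gamma_1$, is $B$-invariant. It projects to the invariant measure on $\Theta_0\bar x$, and equals $\nu_x$ by \eqref{lift}. Thus $\nu_x$ is $\Gamma_0$-ergodic, with support $\overline{\Gamma_0x}$.

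\medskip
\noindent\underline{Averages and trajectories.}
The Cesàro averages of $\delta_{g^t}*m_{\Theta_0}$ tend to the Haar measure of $\Theta$, because $g$ generates a dense subgroup of $\Theta/\Theta_0$. As $x$ is generic, $\Theta$ is transitive on $\bar X$. Using \eqref{lift} again, we get
\begin{equation}\label{cesaro}
\frac1n\sum_{t<n}\mu^{*t}*\delta_x\to m_X ,
\end{equation}
and $m_X$ is ergodic by Lemma~\ref{closures}. So far the empirical measures have played no role, and \eqref{cesaro} holds for all generic points.

Almost surely, every limit point $\nu$ of the empirical measures is a probability measure. It is stationary by Breiman's law of large numbers \cite[Lemma~3.2]{BQ3}, and carried by generic points by Proposition~\ref{generic}(ii). (If $\kb=0$, the $L_i$ are transitive and every point is generic.) Integrating \eqref{cesaro} against $\nu$ gives $\nu=m_X$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thA} and \ref{thC}]
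Take the model of Proposition~\ref{reduction}. Its empirical measures are tight, by Theorem~\ref{BS}(ii) and properness. The images of $\hat\Gamma$ and $\hat\Gamma_0$ are dense in $\Gamma$ and $\Gamma_0$. Pushing the conclusions of Proposition~\ref{model} to $\Omega$ therefore gives everything except homogeneity. Note that $g^n\nu_x$ does not depend on the choice of $g\in S$.

Suppose that $H=H^{nc}$. Then $\Ad\Gamma_0$ is Zariski dense in $H$, so Theorem~\ref{BS}(iii) applies to a measure $\mu_0$ with finite first moment and support $\Gamma_0$. In particular $Y_0=\overline{\Gamma_0x}$ is homogeneous. Since $\nu_x$ is ergodic with support $Y_0$, almost every point has a dense orbit in $Y_0$. The Cesàro averages of the $\mu_0$-walk from such a point tend to $\nu_{Y_0}$. Integrating against $\nu_x$ gives $\nu_x=\nu_{Y_0}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thB}]
If $\Gamma_0x$ is dense in $Y$, then $g^n\nu_x=\nu_Y$ for all $n$. Conversely, if $\mu^{*n}*\delta_x$ converges, its limit equals both the limit point $\nu_x$ and the Cesàro limit $\nu_Y$. Comparing supports completes (i).

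In (ii), the group $M$ of Proposition~\ref{reduction} is trivial, the components of the model are copies of components of $Y$, and $\kl=0$. So $B_i=N_i$, and $\nu_x$ is a convex combination of the homogeneous measures on the finitely many components of $Y$. As $g$ permutes these measures, $g^n\nu_x$ is periodic. It equals $\nu_Y$ if $Y$ is connected.
\end{proof}

\section{Conclusion}\label{Sec7}

We end with three questions that the argument leaves open.

\begin{description}
\item[Rates.] Lusin's theorem and Ratner's theorems make the proof ineffective. The rates of \cite{BH2} concern Zariski-dense walks on simple groups, and one would like analogues in the presence of intermediate invariant subspaces.
\item[Other local fields.] The theorems of \cite{BQ2,BQ3} hold for products of real and $p$-adic groups. Resampling makes sense there, but we have not checked the other steps.
\item[Non-reductive groups.] Bénard and de Saxcé ask what remains true when $H$ is only perfect, or generated by unipotent elements. We rely on the splitting $\kn=\kl\oplus\kb$ into an isometric part and a uniformly expanded part, which is not available in those cases.
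\end{description}

\end{document}
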